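\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\on}{\operatorname}
\newcommand{\Jet}{\operatorname{1-Jet}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\wh}{\operatorname{wh}}
\newcommand{\ctr}{\operatorname{ctr}}
\newcommand{\dec}{\operatorname{dec}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Integration of Arbitrary Courant Algebroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We integrate every Courant algebroid to a finite dimensional Lie 3-groupoid with a multiplicative symplectic form on its 2-simplices. Its germ is a local Lie 2-groupoid. We show that a global Lie 2-groupoid with such a form exists if and only if certain monodromy groups are uniformly discrete. This is always so for transitive Courant algebroids. When it is not so, no Lie 2-groupoid integrates the Courant algebroid, with or without a form.
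\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Liu, Weinstein and Xu \cite{LWX} asked for the global object corresponding to a Courant algebroid, and \v{S}evera \cite{Se05} proposed a 2-groupoid with a symplectic form on its 2-simplices. For \emph{exact} Courant algebroids, Li-Bland and \v{S}evera \cite{LBS} constructed a finite dimensional \emph{local} Lie 2-groupoid of this kind, and proved that it differentiates to the given Courant algebroid. Their theorem leaves two questions.
\begin{description}
\item[Question 1] Can the hypothesis of exactness be removed?
\item[Question 2] When can the local 2-groupoid be replaced by a global one?
\end{description}

The closest result on Question~1 is due to \v{S}evera and \v{S}ira\v{n} \cite{SS}. They integrate any Courant algebroid to local symplectic 2-groupoids over coordinate charts of the base, and these glue up to coherent homotopy. As for Question~2, Mehta and Tang integrated the standard Courant algebroid globally with a degenerate 2-form \cite{MT11}, and all exact ones with a weakly symplectic form in infinite dimensions \cite{MT18}. Global integrations of other special classes appear in \cite{SZ,Al,Ro}. Over a point, Henriques \cite{He} found a period obstruction to integrating a Lie 2-algebra to a Lie 2-group, and Rogers and Wolfson \cite{RW} integrated Lie $\infty$-algebras to finite dimensional Lie $\infty$-groups. The problem over a general base is raised again in \cite{CdH}.

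In this paper, we answer both questions. Every Courant algebroid integrates to a finite dimensional Lie 3-groupoid with a multiplicative symplectic form on the whole space of 2-simplices, and its germ is a strictly-2-symplectic local Lie 2-groupoid in the sense of \cite{LBS} (Theorem~\ref{thm:A}). There is a global Lie 2-groupoid with such a form if and only if the monodromy groups of Definition~\ref{def:mon} are uniformly discrete, and otherwise there is no integrating Lie 2-groupoid at all (Theorem~\ref{thm:B}). The condition holds for all transitive Courant algebroids, and fails for a regular one over $S^3\times S^1$. These theorems are analogues, one degree higher, of those of Tseng and Zhu \cite{TZ} and of Crainic and Fernandes \cite{CF} for Lie algebroids.

Our construction starts from the infinite dimensional simplicial space of \cite{Se05,He,SS}. Instead of fixing a gauge on all simplices, as in \cite{Ge,SS}, we choose finite dimensional transversals to the homotopy classes of edges and of triangles. The transversals need not be connected, so we can modify the natural 2-form independently near different edges. We show that each edge then determines an isometry between two fibres of the Courant algebroid, and that the form is non-degenerate at a triangle unless the holonomy of these isometries has the eigenvalue $-1$. Finally, we choose the isometries so that this never happens.

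\section{Background}
\begin{remark}[Conventions]
Manifolds are finite dimensional and second countable. As is usual for Lie groupoids, in a Lie $n$-groupoid we allow the spaces of simplices of dimension $\geq n$ to be non-Hausdorff. The base $M$ is Hausdorff, and we may assume it is connected. We write $I=[0,1]$. A form \emph{vanishes on} a face if its pullback to that face is zero.
\end{remark}

\subsection{Lie $n$-groupoids and their 1-jets}\label{sec:jet}
A Lie $n$-groupoid is a simplicial manifold $Y$ whose horn maps $Y_k\to\Lambda^k_jY$ are surjective submersions, and are diffeomorphisms for $k>n$ \cite{He}. A local Lie $n$-groupoid is the corresponding notion for germs along $Y_0$ \cite{LBS}. A form $\alpha$ on $Y_k$ is \emph{multiplicative} if $s_i^*\alpha=0$ for all $i$ and $\delta\alpha:=\sum(-1)^id_i^*\alpha=0$.

Let $E_k\R^{0|1}=(\R^{0|1})^{k+1}$. The simplicial maps $E_\bullet\R^{0|1}\to Y$ are represented by an $NQ$-manifold $\Jet(Y)$ with base $Y_0$, which depends only on the germ of $Y$. Its grading and its homological vector field come from the action of $\underline{\on{End}}(\R^{0|1})$. Along the base, its tangent bundle in degree $-k$ is naturally the kernel of $TY_k\to T\Lambda^k_0Y$. This is due to \v{S}evera \cite{Se07}; see \cite{LRWZ,CdH} for complete proofs. If $\alpha$ is a multiplicative 2-form on $Y_2$, its pullback by $\Jet(Y)\times E_2\R^{0|1}\to Y_2$, evaluated along the first factor, is $(\theta_1-\theta_0)(\theta_2-\theta_1)\Jet(\alpha)$ \cite{LBS}.

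\subsection{Courant algebroids}
A Courant algebroid is an $NQ$-manifold $Z$ with a $Q$-invariant symplectic form $\omega$ of degree 2 \cite{Se05,Roy}. We fix one, with base $M$, underlying vector bundle $E$ and anchor $\rho$. At $x\in M$ the tangent space of $Z$ is the complex
$$V_x=\big(C_x\xrightarrow{\ \partial\ }E_x\xrightarrow{\ \rho\ }T_xM\big),\qquad C:=T^*M,$$
in degrees $-2,-1,0$. Up to sign, $\partial$ is the adjoint of $\rho$.

\begin{definition}[cf.\ \cite{LBS}]
A \emph{strictly-2-symplectic} (local) Lie $n$-groupoid is a (local) Lie $n$-groupoid $X$ with a multiplicative symplectic form $\omega_X$ on $X_2$. It \emph{integrates} $Z$ if $(\Jet(X),\Jet(\omega_X))\cong(Z,\omega)$.
\end{definition}

\subsection{Fields and homotopies}\label{sec:fields}
The material in this subsection is a variant of \cite[\S\S3--5]{SS}. A \emph{field} on a manifold with corners $N$ is an $NQ$-map $A:T[1]N\to Z$. We denote the constant field at $x\in M$ by $x$. The fields on the simplices $\Delta^n$ form a simplicial space $K$, with the $C^\infty$ topology. We call a map between such spaces \emph{smooth} if it is continuous and preserves smooth finite dimensional families. The maps below are built from continuous linear operations and from solutions of ordinary differential equations with parameters, so they are smooth and their domains are open.

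The sections of $A^*TZ$ form a differential graded $\Omega(N)$-module $(\mc C_A(N),D)$. First order variations of $A$ are cocycles of degree $0$. The form $\omega$ gives a pairing $\mc C^i_A\times\mc C^j_A\to\Omega^{i+j+2}(N)$ with
\begin{equation}\label{eq:pair}
\la\alpha,\alpha'\ra=-(-1)^{ij}\la\alpha',\alpha\ra,\qquad d\la\alpha,\alpha'\ra=\la D\alpha,\alpha'\ra+(-1)^i\la\alpha,D\alpha'\ra.
\end{equation}
We will fix its overall sign in \S~\ref{sec:proofA}.

A \emph{homotopy} is a field on $N\times I$. Equivalently, it is a curve of fields $A_\tau$ together with $\xi_\tau\in\mc C^{-1}_{A_\tau}(N)$ such that $\partial_\tau A_\tau=D\xi_\tau$. It is \emph{constant} on a face if $\xi_\tau$ vanishes there. We write $A\simeq A'$ if two simplices are joined by a homotopy which is constant on the boundary (a homotopy rel $\partial$).

Choose finitely many sections spanning $E$, whose anchors are bounded for some complete metric on $M$. Choose also finitely many functions whose differentials span $T^*M$. The Hamiltonian vector fields $\mathsf v_a$ of all these generate the projective module of vector fields tangent to the fibres of $Z\to M$. So there are linear functionals $\mathsf v^a$ on this module with $\mathsf v=\sum\mathsf v^a(\mathsf v)\mathsf v_a$.

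Given time dependent forms $\xi^a$ on $N$ of degree $-1-|\mathsf v_a|$, which we call \emph{controls}, consider the flow of $[d+Q,\sum\xi^a\mathsf v_a]$ on $T[1]N\times Z$. It exists for all time: its speed on $M$ is bounded, and the coordinates of degrees 1 and 2 successively satisfy inhomogeneous linear equations. It covers the identity of $T[1]N$, commutes with $d+Q$, and preserves $\omega$ on the fibres. It therefore moves any field through a homotopy. Every homotopy arises in this way, from the controls $\mathsf v^a(\xi_\tau)$.

Suppose $N$ is compact and convex, with a base point $p$. Contracting $N$ linearly to $p$ gives a homotopy from $x=A(p)$ to $A$. Let $\ctr(A)$ be its controls and $\Psi_A$ their time one flow. Let $\dec(x,\xi)$ be the field obtained from the constant field $x$ with arbitrary controls $\xi$. Then
$$A=\Psi_A(x)=\dec(x,\ctr(A)).$$
These constructions commute with pullback by affine maps preserving the base points. They exhibit $K_n$ as a smooth retract of the product of $M$ with a separable Fr\'echet space.

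\begin{lemma}\label{lem:ext}
\begin{enumerate}
\item Let $A\in K_n$. Compatible homotopies of some faces of $A$ extend to a homotopy of $A$. The extension depends smoothly on the data, and is constant if the given homotopies are.
\item Every horn in $K$ has a filler. Fillers can be chosen smoothly, and so as to pass through any one given simplex.
\end{enumerate}
\end{lemma}
\begin{proof}
Compatible forms on a union of faces extend to $\Delta^n$ by a continuous linear operator. For (1), apply this operator to the controls. For (2), apply it to the controls of the horn, based at its apex. To pass through a given simplex, add fixed controls which vanish on the horn.
\end{proof}

So $K$ is a Kan complex. The relation $\simeq$ is its usual relation of homotopy rel boundary. Indeed, a prism can be triangulated, and a simplicial homotopy can be pulled back by $(t_0,\dots,t_n,\tau)\mapsto(t_0,\dots,t_{n-1},(1-\tau)t_n,\tau t_n)$.

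The derivative of $\Psi_A$ is an isomorphism
\begin{equation}\label{eq:triv}
\mc C_A(N)\cong\Omega(N)\otimes V_x
\end{equation}
which preserves differentials and pairings and is smooth in $A$. On simplices we always use \eqref{eq:triv} with base point the vertex $0$. The Poincar\'e lemma now gives the following facts, with primitives provided by smooth linear operators.
\begin{itemize}
\item[(P1)] The subcomplex of $\mc C_A(\Delta^n)$ vanishing on a horn $\Lambda^n_j$ is acyclic. The same holds for the pair $(\Delta^n\times I,\Lambda^n_j\times I)$.
\item[(P2)] For the subcomplex vanishing on $\partial\Delta^n$, integration identifies the cohomology in degree $k$ with $H^{k-n}(V_x)$.
\end{itemize}

\subsection{Monodromy groups}
Put $\gamma=t_0dt_2-t_2dt_0\in\Omega^1(\Delta^2)$ and $\nu=d\gamma$. Then $\gamma$ vanishes on the edges $01$ and $12$, and restricts to $dt$ on $02$.

By \eqref{eq:triv}, each $w\in\ker\partial_x$ extends uniquely to a cocycle $\tilde w\in\mc C_A^{-2}(N)$. The equations for a field are affine in its components of degree 2. Hence, for any closed 2-form $\eta$, translating these components by $\eta\tilde w$ gives a new field $A+\eta\tilde w$. In particular $x+\nu w$ is a triangle with constant edges, and $w\mapsto[x+\nu w]$ is a homomorphism $\ker\partial_x\to\pi_2(K,x)$.

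\begin{definition}\label{def:mon}
The \emph{monodromy group} at $x$ is
$$\mc N_x=\{w\in\ker\partial_x\mid x+\nu w\simeq x\}\subset T^*_xM.$$
The monodromy groups are \emph{uniformly discrete} if some neighbourhood of the zero section of $T^*M$ contains no non-zero element of any $\mc N_x$.
\end{definition}

\section{Integration to a 3-groupoid}
\subsection{Edges}\label{sec:edges}
Along a path $a\in K_1$ with source $x$, we write elements of $\mc C_a^{-1}(I)$ as $(\lambda,\mu\,dt)$, where $\lambda:I\to E_x$ and $\mu:I\to C_x$. We write elements of $\mc C^0_a(I)$ as $(v,\varepsilon\,dt)$, where $v:I\to T_xM$ and $\varepsilon:I\to E_x$. For $\zeta:I\to C_x$ in $\mc C_a^{-2}(I)$, the formulas are
$$D\zeta=(\partial\zeta,\dot\zeta\,dt),\qquad D(\lambda,\mu\,dt)=(\rho\lambda,(\dot\lambda-\partial\mu)dt),$$
and $(v,\varepsilon\,dt)$ is a cocycle when $\dot v=\rho\varepsilon$. Define
$$\ell(v,\varepsilon\,dt)=\Big(v(0),\int_I\varepsilon\,dt\Big)\in T_xM\oplus E_x,\qquad\wh(v,e)=(v+t\rho e,\;e\,dt).$$
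Every cocycle $\alpha$ of degree $0$ can be written uniquely as
\begin{equation}\label{eq:wh}
\alpha=\wh(\ell\alpha)+D(\lambda_\alpha,0),\qquad\lambda_\alpha(0)=\lambda_\alpha(1)=0.
\end{equation}
We will also use the following observation.
\begin{itemize}
\item[(P3)] If $\xi=(\lambda,\mu\,dt)$ is closed, $\lambda(0)=0$ and $\int_I\mu\,dt=0$, then $\xi=D\zeta$, where $\zeta=\int_0^t\mu$ vanishes at both ends.
\end{itemize}

A \emph{slice} is a manifold $W$ with a smooth map $\phi:W\to K_1$ such that $\ell\circ d\phi$ is everywhere invertible, and with a smooth left inverse $\chi$ of $\phi$ which is defined near $\phi(W)$ and preserves sources. The source and target maps $W\to M$ of a slice are submersions, and open subsets of slices are slices.

There is a slice through every path. Indeed, varying the source with fixed controls realizes any first component of $\ell$. A homotopy with $\lambda(0)=0$, $\lambda(1)=e$ and $\mu=0$ realizes $(0,e)$. We obtain $\chi$ from the source and finitely many linear functionals of the controls, by the inverse function theorem.

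There is also a \emph{unit slice} $W_0$, a neighbourhood of the zero section of $E$. Here $\phi(e)$, for $e\in E_x$, is the homotopy of the 0-simplex $x$ with constant controls $\mathsf v^a(e)$. Along the zero section, $\phi$ gives the constant paths and $d\phi=\wh$. The map sending a path with source $x$ and controls $\xi^a(t)$ to $\sum(\int_I\xi^a)\mathsf v_a(x)\in E_x$ is a left inverse of $\phi$ to first order along the zero section. The inverse function theorem again gives $\chi$.

\begin{lemma}\label{lem:str}
Let $W$ be a slice. Each path $a$ in some neighbourhood of $\phi(W)$ has a homotopy rel $\partial$ to a path $\phi(r_1(a))$, where $r_1(a)\in W$. Both depend smoothly on $a$. If $a=\phi(g)$, then $r_1(a)=g$ and the homotopy is constant.
\end{lemma}
\begin{proof}
Let $x$ be the source of $a$ and $g_0=\chi(a)$. For $g\in W$ with source $x$, put
$$a_{g,\tau}=\dec\big(x,\;\ctr\phi(g)+(1-\tau)(\ctr a-\ctr\phi(g_0))\big).$$
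The condition $\ell(\frac{d}{d\tau}a_{g(\tau),\tau})=0$, with $g(0)=g_0$, is an ordinary differential equation for $g(\tau)$. When $a=\phi(g_0)$ it is non-singular and its solution is constant, so it is solvable on $I$ for all nearby $a$. By \eqref{eq:wh}, $a_{g(\tau),\tau}$ is a homotopy rel $\partial$ from $a$ to $\phi(g(1))$.
\end{proof}

Choose a slice through each path. Since $K_1$ is second countable, countably many of the neighbourhoods in Lemma~\ref{lem:str} cover it. From now on, $W$ is the disjoint union of the corresponding slices and of $W_0$. So every path is homotopic rel $\partial$ to one in $\phi(W)$. In \S~\ref{sec:form} we will ask that the slices be small.

Let $K^W$ be the simplicial space of simplices of $K$ with each edge labelled by a point of $W$ lying over it. The degeneracies use the zero section of $W_0$. In $K^W$, the relation $\simeq$ includes equality of labels.

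\subsection{Triangles}
Put $P=K^W_2$ and $\Lambda=W\times_MW$, and let $h:P\to\Lambda$ record the edges $01$ and $12$. The map $h$ has a smooth local section through any point: use Lemma~\ref{lem:ext}(2), apply Lemma~\ref{lem:str} to the edge $02$, and extend the resulting homotopy by Lemma~\ref{lem:ext}(1).

Let $p\in P$ have field $A$, edges $g_{ij}$ and first vertex $x$. A \emph{variation} of $p$ is a cocycle $\alpha\in\mc C_A^0(\Delta^2)$ together with vectors $u_{ij}\in T_{g_{ij}}W$ such that $\alpha|_{ij}=d\phi(u_{ij})$. It is \emph{vertical} if $u_{01}=u_{12}=0$. It is \emph{null} if all $u_{ij}=0$ and $\alpha=D\xi$ with $\xi$ vanishing on $\partial\Delta^2$. Let $\mc T_p$ be the space of variations modulo null ones.

The $C_x$-valued component $\alpha^{(2)}$ of $\alpha$ is a 2-form, and we set
$$\per(\alpha)=-\int_{\Delta^2}\alpha^{(2)}\in C_x.$$
This vanishes on null variations. If $\alpha$ is vertical, then by (P1) we have $\alpha=D\xi$ with $\xi$ vanishing on $01$ and $12$. Writing $\xi|_{02}=(\lambda,\mu\,dt)$, Stokes' theorem gives
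\begin{equation}\label{eq:per}
\per(\alpha)=\int_I\mu\,dt.
\end{equation}

\begin{lemma}\label{lem:null}
\begin{enumerate}
\item A vertical variation with $\per=0$ is null. A smooth curve in $P$ whose velocities are of this kind is a homotopy rel $\partial$, with smooth dependence on parameters.
\item Let $p_\epsilon$ and $q_\epsilon$ be curves in a fibre of $h$, joined by a smooth family of homotopies rel $\partial$. Then $\per(\partial_\epsilon p_\epsilon)=\per(\partial_\epsilon q_\epsilon)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) With $\xi$ as above, $\ell\,d\phi(u_{02})=(0,-\partial\int\mu\,dt)=0$, so $u_{02}=0$. By (P3), $\xi|_{02}=D\zeta$ with $\zeta$ vanishing at the ends. Extend $\zeta$ to $\Delta^2$ so that it vanishes on the other edges. Then $\xi-D\zeta$ is the required primitive, and it is given by a smooth linear formula in $\alpha$.

(2) By (P1), the $\epsilon$-derivative of the field on $\Delta^2\times I$ is $D\xi$, with $\xi$ vanishing on $(01\cup12)\times I$. On the square $02\times I$, both the field and $D\xi$ are pulled back from the edge. So the $C_x$-valued component of $\xi$ is a closed 1-form on the square, and it vanishes on the two sides over the ends of the edge. Apply Stokes' theorem and \eqref{eq:per}.
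\end{proof}

For $w\in C_x$, define a vector field $w^\sharp$ on the fibre of the source map $W\to M$ over $x$ by
\begin{equation}\label{eq:sharp}
\ell\,d\phi(w^\sharp)=(0,-\partial w).
\end{equation}
By \eqref{eq:wh}, $d\phi(w^\sharp)=D(\lambda,w\,dt)$, where $\lambda$ vanishes at the ends. Hence the integral curve of $w^\sharp$ starting at $g_{02}$ is a homotopy rel $\partial$ of the edge $02$. Extend it to a homotopy of $p$ which is constant on the other edges, and call the end point $m_wp\in P$. This is defined for small $w$. We have $h(m_wp)=h(p)$ and $m_0p=p$. By \eqref{eq:per}, the map $\per\circ\,\partial_w(m_wp)$ is the identity of $C_x$ at $w=0$.

\begin{lemma}\label{lem:log}
On a neighbourhood of the diagonal in $P\times_\Lambda P$ there are a smooth function $\log(p,q)\in C_x$ and a smooth family of homotopies $m_{\log(p,q)}p\simeq q$, with the following properties.
\begin{enumerate}
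\item If $q=p$, then $\log(p,q)=0$, the homotopy is constant, and the vertical derivative of $\log(p,\cdot)$ is $\per$.
\item The function $\log(p,\cdot)$ is constant along homotopies rel $\partial$.
\end{enumerate}
\end{lemma}
\begin{proof}
Interpolate linearly between the controls of $p$ and $q$, based at the vertex $1$. This gives a curve of fields with fixed edges $01$ and $12$. Correct the edge $02$ by Lemmas~\ref{lem:str} and~\ref{lem:ext}(1), which changes neither end of the curve. We obtain a curve $q_\tau$ from $p$ to $q$ in a fibre of $h$, which is constant if $p=q$.

Now solve the ordinary differential equation
$$\per\Big(\frac{d}{d\tau}m_{w(\tau)}q_\tau\Big)=0,\qquad w(1)=0.$$
When $p=q$ it is non-singular with solution zero, so it is solvable on $I$ near the diagonal. Put $\log(p,q)=w(0)$. Lemma~\ref{lem:null}(1) provides the homotopy.

For a curve $q_\epsilon$ in the fibre of $p$, Lemma~\ref{lem:null}(2) gives $\per(\partial_\epsilon q_\epsilon)=\per(\partial_\epsilon m_{\log(p,q_\epsilon)}p)$. After shrinking the neighbourhood, $\per\circ\,\partial_w(m_wp)$ is invertible at $w=\log(p,q)$. The remaining claims follow.
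\end{proof}

A \emph{chart} is a manifold $S$ with a smooth map $\iota:S\to P$ such that $(dh,\per)\circ d\iota:T_sS\to T\Lambda\oplus C_x$ is invertible for all $s$. By Lemma~\ref{lem:null}(1), we then have $T_sS\cong\mc T_{\iota(s)}$. If $\sigma$ is a local section of $h$, then $(y,w)\mapsto m_w\sigma(y)$ is a chart near $w=0$. So there is a chart through every point of $P$.

\begin{lemma}\label{lem:chart}
Let $\iota:S\to P$ be a chart and $s_0\in S$. There is a smooth map $r_2$ from a neighbourhood of $\iota(s_0)$ to $S$ such that
\begin{enumerate}
\item $r_2\iota$ is the identity near $s_0$, and $r_2$ is constant along homotopies rel $\partial$;
\item $q\simeq\iota r_2(q)$, by two successive homotopies which are smooth in $q$ and constant for $q=\iota(s_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a local section of $h\iota$ through $s_0$, and let $\sigma$ be its composition with $\iota$. Put $\pi(q)=\big(h(q),\log(\sigma h(q),q)\big)$. By Lemma~\ref{lem:log}, $\pi\iota$ is a local diffeomorphism at $s_0$. Take $r_2=(\pi\iota)^{-1}\pi$. Both $q$ and $\iota r_2(q)$ are homotopic to $m_{\log(\sigma h(q),q)}\sigma h(q)$.
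\end{proof}

We need one chart $S_0$ which contains all the degenerate triangles. Let $\xi(a,b)$ be the extension to $\Delta^2$ of the controls of $(a,b)\in\Lambda$, based at the vertex $1$, and write $1$ for a unit edge. The controls
$$\xi(a,b)+\big(\ctr(s_1a)-\xi(a,1)\big)+\big(\ctr(s_0b)-\xi(1,b)\big)$$
define a filler of $(a,b)$ which equals $s_1a$ when $b=1$, and $s_0b$ when $a=1$. Correct its edge $02$ by Lemma~\ref{lem:str}. Near $b=1$ use the slice containing $a$, and near $a=1$ use the slice containing $b$. These rules agree where both apply, since the slice is then $W_0$.

We obtain a section $\sigma$ of $h$ on a neighbourhood of the degenerate horns. Let $S_0$ be the chart $(y,w)\mapsto m_w\sigma(y)$. Its zero section receives smooth maps $s_0,s_1$ from $W$, which agree on $M$. If we use this $\sigma$ in the proof of Lemma~\ref{lem:chart}, then $r_2$ is defined near all the constant triangles at once, and the homotopies are constant at each of them.

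Since $P$ is second countable, we can choose a countable disjoint union of charts $\iota:S\to P$ which includes $S_0$ and meets every class of $\simeq$.

\subsection{The 3-groupoid}
Let $L$ be the simplicial space of simplices of $K^W$ with each triangle labelled by a point of $S$ lying over it. Thus $L_0=M$, $L_1=W$ and $L_2=S$. Let $X$ be the 3-truncation of $L$ \cite{He}: two simplices of $L$ are identified if their corresponding 3-faces have the same labels and are homotopic rel $\partial$.

\begin{proposition}\label{prop:X}
$X$ is a Lie 3-groupoid, and the maps $X_3\to\Lambda^3_jX$ are local diffeomorphisms. Hence its germ is a local Lie 2-groupoid.
\end{proposition}
\begin{proof}
Horns of dimension $1$ are filled by unit edges. To fill any other horn in $L$, first fill it in $K$. In dimension $2$, deform the missing edge into $\phi(W)$ and then the triangle into $\iota(S)$. In dimension $3$, deform the missing face into $\iota(S)$. These homotopies extend by Lemma~\ref{lem:ext}(1). In higher dimensions no label is missing. So $L$ is a Kan complex, and $X$ is a 3-groupoid in sets. By Lemmas~\ref{lem:ext}, \ref{lem:str} and~\ref{lem:chart}, the same procedure fills smooth families of horns locally, through any given filler. In particular, the horn maps in dimensions $1$ and $2$ are surjective submersions, so the spaces $\Lambda^3_jX$ are manifolds.

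We claim that if $B',B''\in L_3$ are close enough to a given $B\in L_3$ and have the same $j$-th horn, then they are equal in $X_3$. Interpolate linearly between their controls based at the vertex $j$. By (P1), the resulting curve is a homotopy which is constant on the horn. Its $j$-th faces $q_\tau$ therefore form a homotopy rel $\partial$. By Lemma~\ref{lem:chart}(1), $B'$ and $B''$ have the same label on this face, so $q_0=q_1$. By Lemma~\ref{lem:log}, $\log(q_0,q_\tau)=0$, and we get homotopies from $q_\tau$ to $q_0$ which are constant for $\tau=0,1$. Extending them gives a curve from $B'$ to $B''$ with fixed boundary. Since $H^{-3}(V_x)=0$, (P2) shows that this curve is a homotopy rel $\partial$. This proves the claim.

Suppose two local sections of $L_3\to\Lambda^3_jX$ have the same class in $X_3$ at one point. Apply the controls of a homotopy at that point to the whole of one section. The sections now agree at that point, so by the claim they have the same classes nearby. Thus the local sections make $X_3$ an \'etale space over $\Lambda^3_jX$. The claim also shows that $L_3\to X_3$ is smooth, so $X_3$ is second countable. A map into $X_3$ is smooth exactly when it lifts locally to a smooth family in $L_3$. Hence the smooth structure does not depend on $j$, and the faces and degeneracies are smooth.

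Finally, a smooth family of 4-horns in $X$ lifts locally to $L$, and can be filled there. So the missing face depends smoothly on the horn. Simplices of $X$ of dimension $\geq4$ are determined by their 3-faces, and it follows that all higher horn maps are diffeomorphisms.
\end{proof}

\subsection{The 2-form}\label{sec:form}
Any smooth family of triangles carries the 2-form $\omega_0(\alpha,\alpha')=\int_{\Delta^2}\la\alpha,\alpha'\ra$, obtained by fibre integration of $\omega$, as in \cite{Se05,SS}. It is closed, and it vanishes on families of degenerate triangles. For cocycles $\alpha,\alpha'$ the form $\la\alpha,\alpha'\ra$ is closed. So by Stokes' theorem, $\omega_0$ is unchanged by smooth families of homotopies rel $\partial$, and $\delta\omega_0=0$. Consequently, if $\beta\in\Omega^2(W)$ is closed and vanishes on $W_0$, then
\begin{equation}\label{eq:omegaX}
\omega_X=\omega_0+\delta\beta\in\Omega^2(S)
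\end{equation}
is closed and multiplicative. We now choose $W$ and $\beta$ so that it is non-degenerate everywhere.

Let $g\in W$ have source $x$ and target $y$, and let $\beta\in\wedge^2T_g^*W$. A \emph{$\beta$-pair} consists of $u\in T_gW$ and $\xi\in\mc C^{-1}_{\phi(g)}(I)$ such that $D\xi=d\phi(u)$ and the functional
\begin{equation}\label{eq:f}
f(u')=\int_I\la\xi,d\phi(u')\ra+\beta(u,u'),\qquad u'\in T_gW,
\end{equation}
is zero. The pairs $(0,D\zeta)$, with $\zeta$ vanishing at the ends, are called \emph{trivial}. We say $(g,\beta)$ is \emph{regular} if each vector in $E_x$ is $\xi(0)$ for a $\beta$-pair which is unique modulo trivial ones. In this case we define $\Theta(g,\beta):E_x\to E_y$ by
$$\xi(1)=-\Theta(g,\beta)\,\xi(0).$$
Taking $u'=u$ in \eqref{eq:f} and using \eqref{eq:pair}, we see that $\Theta(g,\beta)$ is an isometry. The trivialization \eqref{eq:triv} gives another isometry $R(g):E_x\to E_y$.

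\begin{lemma}\label{lem:edge}
Regularity is an open condition on $(g,\beta)$, and $\Theta$ is continuous. If $G\in O(E_x)$ and $1+G$ is invertible, then $\Theta(g,\beta)=R(g)G$ for some regular $(g,\beta)$. If $g$ is a unit, then $(g,0)$ is regular and $\Theta(g,0)=1$.
\end{lemma}
\begin{proof}
We work in the trivialization \eqref{eq:triv}. Write $(v,e)=\ell\,d\phi(u)$, and write \eqref{eq:wh} as $d\phi(u)=\wh(v,e)+D\lambda_u$. By (P3), the solutions $(u,\xi)$ of $D\xi=d\phi(u)$, modulo trivial pairs, are parametrized by $(\lambda_0,\lambda_1,\mu)\in E_x\oplus E_x\oplus C_x$:
$$\xi=\big((1-t)\lambda_0+t\lambda_1+\lambda_u,\;\mu\,dt\big),\qquad v=\rho\lambda_0,\qquad e=\lambda_1-\lambda_0-\partial\mu.$$
Regularity means that $(\lambda_0,\lambda_1,\mu)\mapsto(\lambda_0,f)$ is invertible. The source and target of this map have the same dimension, which proves the first assertion.

Integrating by parts with \eqref{eq:pair} gives
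$$f(u')=-\tfrac12\la\lambda_0+\lambda_1,e'\ra+\la\mu,v'+\tfrac12\rho e'\ra+(\beta_0+\beta)(u,u'),$$
where
$$\beta_0(u,u')=\int_I\Big(\la\lambda_u,\wh(v',e')\ra-\la\lambda_{u'},\wh(v,e)\ra+\la\lambda_u,D\lambda_{u'}\ra\Big)$$
is skew-symmetric. Take $\beta(u,u')=-\beta_0(u,u')+\frac12\la Je,e'\ra$, where $J=(G-1)(G+1)^{-1}$ is skew. Then $f=0$ if and only if $\mu=0$ and $\lambda_0+\lambda_1=J(\lambda_1-\lambda_0)$. The last equation says that $\lambda_1=-G\lambda_0$. At a unit we have $\lambda_u=0$, so $G=1$ gives $\beta=0$.
\end{proof}

\begin{lemma}\label{lem:nondeg}
Suppose the three edges of $p=\iota(s)$ are regular for $\beta$, with isometries $\Theta_{ij}$. If $\Theta_{02}+\Theta_{12}\Theta_{01}$ is invertible, then $\omega_X$ is non-degenerate at $s$.
\end{lemma}
\begin{proof}
Let $(\alpha,u)\in\mc T_p\cong T_sS$ be in the kernel. Pairing it with the variations $\nu w$, for $w\in\ker\partial_x$, shows that the class of $\alpha$ in $H^0(V_x)=(\ker\partial_x)^*$ is zero. So $\alpha=D\xi$ for some $\xi\in\mc C^{-1}(\Delta^2)$.

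Let $f_{ij}$ be the functional \eqref{eq:f} associated to $(u_{ij},\xi|_{ij})$, and consider $F=f_{01}+f_{12}-f_{02}$ on $U=\bigoplus T_{g_{ij}}W$. By Stokes' theorem, $\omega_X((\alpha,u),(\alpha',u'))=F(u')$. Thus $F$ vanishes on the image of $\mc T_p$ in $U$.

Each cocycle $\eta\in\mc C^{-1}(\Delta^2)$ defines a functional $F_\eta(u')=\int_{\partial\Delta^2}\la\eta,d\phi(u')\ra$ on $U$. Suppose that all of them vanish on $u'$. Taking $\eta=D\zeta$, with arbitrary values of $\zeta$ at the vertices, shows that the three cocycles $d\phi(u'_{ij})$ agree at the vertices. Extend them to some $\alpha'\in\mc C^0(\Delta^2)$. By (P2), $D\alpha'$ has a relative class in $H^{-1}(V_x)$. For constant $\eta\in\ker\rho$ we have $0=F_\eta(u')=-\int_{\Delta^2}\la\eta,D\alpha'\ra$. The pairing on $H^{-1}(V_x)$ is non-degenerate, so this class is zero. We can therefore make $\alpha'$ closed without changing it on the boundary. So $u'$ is in the image of $\mc T_p$, and $F(u')=0$.

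Since $U$ is finite dimensional, it follows that $F=F_\eta$ for some $\eta$. After replacing $\xi$ by $\xi-\eta$, each $(u_{ij},\xi|_{ij})$ is a $\beta$-pair. The values $\xi_i$ of $\xi$ at the vertices then satisfy
$$\Theta_{12}\Theta_{01}\xi_0=\xi_2=-\Theta_{02}\xi_0.$$
Hence they are all zero, and by regularity the three pairs are trivial. Thus $u=0$, and $\per(\alpha)=0$ by Stokes' theorem. By Lemma~\ref{lem:null}(1), the variation is null.
\end{proof}

Let $\on{Iso}(E)\to M\times M$ be the bundle of isometries $E_x\to E_y$.

\begin{lemma}\label{lem:frames}
There is an open set $\mc O\subset\on{Iso}(E)$ with the following properties.
\begin{enumerate}
\item It contains all identity maps, and meets every component of every fibre.
\item If $\Theta_{ij}:E_{x_i}\to E_{x_j}$ lie in $\mc O$, and $\Theta_{02}^{-1}\Theta_{12}\Theta_{01}$ lies in the identity component of $O(E_{x_0})$, then $\Theta_{02}+\Theta_{12}\Theta_{01}$ is invertible.
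\end{enumerate}
\end{lemma}
\begin{proof}
Reduce the structure group of $E$ to $G=O(k)\times O(l)$, where $(k,l)$ is the signature. Then $E$ is pulled back from a product $B$ of Grassmannians, and it suffices to construct $\mc O$ over the compact manifold $B$. Let $\mc F\to B$ be the principal $G$-bundle of frames.

Call an indexed family in $G$ \emph{generic} if every polynomial with rational coefficients which vanishes on the matrix entries of finitely many of its members vanishes on the product of their components. A countable generic family can be enlarged by an element of any non-empty open subset of $G$. To see this, take a rational polynomial, in some of the old variables and one new one, which is not identically zero on the relevant components. Rational matrices are dense in $G$, so it remains non-zero as a function of the new variable when the old members are substituted. Now apply Baire's theorem.

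We construct a compact set $\Phi\subset\mc F$ surjecting onto $B$, and a countable generic family $\Gamma$, such that
\begin{equation}\label{eq:Phi}
f^{-1}f'\in\{n^{-1}n'\mid n,n'\in\Gamma\}\quad\text{whenever }f,f'\in\Phi\text{ lie over the same point.}
\end{equation}
The construction is modelled on Whitney's extension theorem. Cover $B$ by compact sets $B_1,\dots,B_m$, each with a trivialization of $\mc F$ on a neighbourhood. Over $B_1$ take one constant generic frame. Suppose $\Phi$ has been constructed over $B'=B_1\cup\dots\cup B_{i-1}$. Write $B_i\smallsetminus B'$ as a countable union of compact sets $Q_j$ whose diameters and distances to $B'$ tend to zero, if there are infinitely many. Over $Q_j$, add to $\Phi$ a frame which is constant in the $i$-th trivialization, and adjoin its value $n_j$ to $\Gamma$. We choose the $n_j$ one at a time, keeping $\Gamma$ generic. For large $j$, we take $n_j$ within $1/j$ of a frame in $\Phi$ at a point of $B'$ nearest to $Q_j$. Then every limit of frames from distinct $Q_j$ lies in the old $\Phi$, so the new $\Phi$ is compact. Nothing has been added over $B'$, and two new frames over the same point differ by some $n_j^{-1}n_{j'}$. This proves \eqref{eq:Phi}.

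Adjoin to $\Gamma$ one more element $n_c$ in each component $c$ of $G$. Let $\mc O_0$ be the compact set consisting of the identity maps and of all $f'n_cf^{-1}$ with $f,f'\in\Phi$. It satisfies (1). By \eqref{eq:Phi}, the holonomy $\Theta_{02}^{-1}\Theta_{12}\Theta_{01}$ of a triple in $\mc O_0$ is conjugate, by a frame, to a word $\mathsf w$ in the members of $\Gamma$. The subgroup $(\mathbb Z/2)^2$ generated by a reflection in each factor of $G$ represents its components (omit a factor if it is trivial). If $\mathsf w$ lies in the identity component, then replacing each letter by its representative turns $\mathsf w$ into $1$. So the polynomial $\det(1+\mathsf w)$ is not identically zero on the product of components, and by genericity it does not vanish on $\Gamma$.

Thus $\mc O_0$ satisfies (2). The composable triples which violate (2) form a closed subset of $\on{Iso}(E)^3$, disjoint from the compact set $\mc O_0^3$. So (2) holds for a neighbourhood $\mc O$ of $\mc O_0$.
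\end{proof}

Call $(g,\beta)$ \emph{good} if it is regular and $\Theta(g,\beta)$ lies in $\mc O$, in the same component of its fibre as $R(g)$. This is an open condition. By Lemma~\ref{lem:edge}, $(g,0)$ is good when $g$ is a unit. Moreover every $g$ has a good $\beta$, because $1+G$ is invertible for a dense set of $G$ in the identity component of $O(E_x)$.

We can now make the choices in \S~\ref{sec:edges}. Shrink $W_0$ so that $\beta=0$ is good on it. On the slice through a given path, take a 2-form with constant coefficients which is good at that path, and shrink the slice so that the form is good everywhere. Then pass to countably many slices as before. This gives $W$ and a closed 2-form $\beta$ which is good at every point.

The bundle $E$ is trivial over any triangle, so $R(g_{02})^{-1}R(g_{12})R(g_{01})$ lies in the identity component. Hence so does $\Theta_{02}^{-1}\Theta_{12}\Theta_{01}$. By Lemmas~\ref{lem:nondeg} and~\ref{lem:frames}, \emph{the form \eqref{eq:omegaX} is symplectic on all of $X_2=S$.}

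\subsection{Proof that $(X,\omega_X)$ integrates $Z$}\label{sec:proofA}
\begin{theorem}\label{thm:A}
Every Courant algebroid $Z$ is integrated by a strictly-2-symplectic Lie 3-groupoid $(X,\omega_X)$ with $X_0=M$, $\dim X_1=\dim M+\on{rank}E$ and $\dim X_2=2\dim X_1$. Its germ is a strictly-2-symplectic local Lie 2-groupoid integrating $Z$.
\end{theorem}
\begin{proof}
Only the 1-jet remains to be computed. Near the constant simplices there is a smooth map $r:K^W\to X$. It is the identity on edges, and on triangles it is the map $r_2$ of the chart $S_0$. On higher simplices, it replaces each triangle $q$ by $\iota r_2(q)$, using Lemmas~\ref{lem:chart} and~\ref{lem:ext}(1). We have $r_2\iota=\on{id}$ near $M$, and simplices of $X$ near $M$ are determined by their triangles. So $r$ is a germ of a simplicial map.

We may apply $r$ to families parametrized by supermanifolds. Indeed, the controls of such a family are finite sums of even monomials in the odd parameters, so it is locally pulled back from an ordinary family in $K_n$. Smooth maps act on it by Taylor expansion, compatibly with composition. Finally, near the constant simplices, $K^W_n$ is a smooth retract of an open subset of $K_n$, by Lemmas~\ref{lem:str} and~\ref{lem:ext}(1).

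Let $\underline{\on{End}}(\R^{0|1})=T[1]\R^{0|1}$ act on $Z$ on the right. A point $\theta\in E_n\R^{0|1}$ defines the affine map $\bar\theta=\sum t_i\theta_i:\Delta^n\to\R^{0|1}$. For $z\in Z$, define the field
$$A_{z,\theta}:\ T[1]\Delta^n\xrightarrow{\ T[1]\bar\theta\ }\underline{\on{End}}(\R^{0|1})\xrightarrow{\ z\cdot\ }Z.$$
This is simplicial in $\theta$, and $A_{z\cdot k,\theta}=A_{z,k\theta}$ for $k\in\underline{\on{End}}(\R^{0|1})$. Let $e$ be the degree one component of the translate of $z$ by $\theta_0$. Since $(\theta_1-\theta_0)^2=0$ and $d\phi=\wh$ along the zero section, the edge $A_{z,(\theta_0,\theta_1)}$ is $\phi((\theta_1-\theta_0)e)$. So $A_{z,\theta}$ lies in $K^W$, and
$$j:Z\to\Jet(X),\qquad j(z)(\theta)=r(A_{z,\theta}),$$
is an $NQ$-map. It is the identity on $M$, and an isomorphism on tangent vectors of degree $-1$.

For $z=w\in C_x$ we have $A_{z,(0,\theta_1,\theta_2)}=x+\theta_1\theta_2\alpha$. Here $\alpha$ vanishes on the edges $01$ and $02$, and $\alpha^{(2)}=\pm2\,dt_1dt_2\,w$. So $\per(\alpha)=\pm w$. By Lemma~\ref{lem:chart}(2), the derivative of $\iota r_2$ at a constant triangle changes $\alpha$ only by a null variation. Hence $j$ is injective on tangent vectors of degree $-2$. The ranks agree, so $j$ is an isomorphism.

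Finally, $r_2^*\omega_X=\omega_0$ near the constant triangles, since $\beta=0$ on $W_0$ and $\omega_0$ is invariant under homotopies rel $\partial$. As $\omega$ is $Q$-invariant of degree 2, the map $z\mapsto A_{z,\theta}$ pulls it back to $(d\bar\theta)^2\omega$. We have
$$\int_{\Delta^2}(d\bar\theta)^2=\pm(\theta_1-\theta_0)(\theta_2-\theta_1),$$
with a sign depending only on conventions. We fix the overall sign of the pairing \eqref{eq:pair} accordingly. By \S~\ref{sec:jet}, $j^*\Jet(\omega_X)=\omega$.
\end{proof}

\section{Integration to a 2-groupoid}
\begin{theorem}\label{thm:B}
For a Courant algebroid $Z$, the following are equivalent.
\begin{enumerate}
\item[(a)] $Z$ is integrated by a strictly-2-symplectic Lie 2-groupoid.
\item[(b)] $Z\cong\Jet(Y)$ as an $NQ$-manifold, for some Lie 2-groupoid $Y$.
\item[(c)] The monodromy groups $\mc N_x$ are uniformly discrete.
\end{enumerate}
In particular, (a) holds for every transitive Courant algebroid.
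\end{theorem}

Clearly (a) implies (b). The last assertion follows because $\ker\partial_x=0$ when $\rho$ is onto. We prove the other two implications in turn.

\subsection{Proof that (c) implies (a)}
Let $X'$ be the 2-truncation of $L$. It is a 2-groupoid in sets, with $X'_1=W$ and $X'_2=S/\!\simeq$. We first show that $S\to X'_2$ is locally injective.

Let $s,s'$ be close to a given point of $S$, and suppose $p=\iota(s)\simeq\iota(s')$. Put $w=\log(p,\iota(s'))$, which is small. Then $m_wp\simeq p$, so these two triangles have the same label on the edge $02$. In other words, the integral curve $g(\tau)$ of $w^\sharp$ returns to its starting point at time $1$. By \eqref{eq:sharp}, in local coordinates $w^\sharp(g)=H(g)\partial w$, where $H$ is continuous and invertible. The curve is short, so $\int_IH(g(\tau))d\tau$ is invertible. Therefore $\partial w=0$, and the curve is constant.

Now consider the field on $\Delta^2\times I$ which defines $m_wp$. On $02\times I$ it is the constant homotopy translated by $d\tau\,dt\,\tilde w$, and it is constant on the other edges. Translating it by $-d(\tau\gamma)\tilde w$ gives a homotopy rel $\partial$ from $p$ to $m_wp-\nu\tilde w$. Translation by $\nu\tilde w$ preserves homotopies rel $\partial$, so
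$$p+\nu\tilde w\simeq m_wp\simeq p.$$
Let $A$ be the field of $p$. The automorphism $\Psi_A^{-1}$ of $T[1]\Delta^2\times Z$ preserves homotopies rel $\partial$, and it is affine in the coordinates of degree 2. Applying it, we get $x+\nu w\simeq x$, that is, $w\in\mc N_x$. By (c), $w=0$. By Lemma~\ref{lem:log}(1) and the definition of a chart, $s'\mapsto\log(\iota(s),\iota(s'))$ is injective on the fibre of $h\iota$, for $s,s'$ near the given point. Hence $s'=s$.

Next, suppose $\iota(s)\simeq\iota(s')$ for arbitrary $s,s'\in S$. Apply the controls of a homotopy between them to all triangles near $\iota(s)$, and then apply the map $r_2$ at $s'$. This gives a smooth germ $(S,s)\to(S,s')$ which preserves classes. So $X'_2$ is a manifold, and $S\to X'_2$ is a surjective local diffeomorphism.

The horn maps of $X'$ in dimension $2$ are therefore surjective submersions. A smooth family of 3-horns in $X'$ lifts locally to $X$, so its missing face is smooth by Proposition~\ref{prop:X}. Thus $X'$ is a Lie 2-groupoid, with the same germ as $X$. The form $\omega_X$ is invariant under smooth families of homotopies rel $\partial$, so it descends to a multiplicative symplectic form on $X'_2$. Theorem~\ref{thm:A} now gives (a). \qed

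\subsection{Proof that (b) implies (c)}
Suppose $Z=\Jet(Y)$. We will assign to small fields a holonomy in $Y$. We work throughout in Hausdorff neighbourhoods of $M$ in the $Y_k$. To obtain one, cover $M$ by a locally finite family of closed sets $F_i$, each contained in a Hausdorff open set $U_i\subset Y_k$. Then take the simplices which lie in $U_i$ whenever their first vertex lies in $F_i$.

Let $Y^{(k)}$ be the $k$-fold d\'ecalage, whose $n$-simplices are the maps from the join $\Delta^{k-1}\star\Delta^n$ to $Y$. It is a Lie 2-groupoid with base $Y_k$. Put $Z^{(k)}=\Jet(Y^{(k)})$, so that $Z^{(0)}=Z$. Omitting one of the first $k$ vertices gives $NQ$-maps $d_j:Z^{(k)}\to Z^{(k-1)}$, for $j<k$. We need three facts.
\begin{itemize}
\item[(D1)] The map $d_k:Y_k\to Y_{k-1}$ is constant along any field on a simplex with values in $Z^{(k)}$. Indeed, it extends to a map from $Y^{(k)}$ to a constant simplicial manifold.
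\item[(D2)] The map $Z^{(1)}\to Z$ is a submersion, and an isomorphism on tangent vectors of degree $-2$. Indeed, its relative horn map in dimension $n$ is $Y_{n+1}\to\Lambda^{n+1}_1Y$.
\item[(D3)] The map $Z^{(k)}\to Z^{(1)}\times_Z\dots\times_ZZ^{(1)}$ ($k$ factors) is a submersion on bases, and an isomorphism on tangent vectors of degrees $-1$ and $-2$. Indeed, on bases it restricts a simplex to the edges through its last vertex. Its relative horn map in dimension $n\geq1$ is a composite of fillings of the horns $\partial\sigma\star\Delta^n\cup\sigma\star\Lambda^n_0$, for the faces $\sigma\subset\Delta^{k-1}$ of positive dimension. These horns have dimension at least $3$, so the fillings are unique.
\end{itemize}
By (D3), the lifts to $Z^{(k)}$ of a field in the fibre product are the horizontal sections of a flat Ehresmann connection.

Using (D2), lift the vector fields $\mathsf v_a$ to $Z^{(1)}$. Let $A\in K_n$, with $n\leq3$, be close to a constant field. For each vertex $i$, let $A_i$ be the field in $Z^{(1)}$ obtained from the unit edge at $A(i)$, using the lifted vector fields and the controls of $A$ based at $i$. It lifts $A$. Put $A_\emptyset=A$ and $y_i=A(i)$. For $J=\{i_0<\dots<i_k\}$ with $k\geq1$, define inductively
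\begin{itemize}
\item $y_J\in Y_k$ to be the value of $A_{J\smallsetminus i_k}$ at the vertex $i_k$, and
\item $A_J$ to be the lift of $(A_{i_0},\dots,A_{i_k})$ to $Z^{(k+1)}$ with value $s_ky_J$ at the vertex $i_k$.
\end{itemize}
These exist for $A$ in an open neighbourhood of the constant fields.

We claim that $d_jy_J=y_{J\smallsetminus i_j}$ and $d_jA_J=A_{J\smallsetminus i_j}$ for $j\leq k$. For $j<k$, the first identity follows from the second one for $J\smallsetminus i_k$. For $j=k$, it follows from (D1), by evaluating $d_kA_{J\smallsetminus i_k}$ at the vertex $i_{k-1}$. The two sides of the second identity lift the same field, and by the first identity they agree at the vertex $i_k$. So they are equal.

All of this commutes with restriction to faces. Hence $\on{hol}(A):=y_{\{0,\dots,n\}}\in Y_n$ commutes with face maps, and it takes constant fields to units.

The triangles of $Y$ whose edge $12$ is a unit form a Lie groupoid $\mc G\rightrightarrows Y_1$, the groupoid of bigons \cite{Zhu}. Its isotropy group at the unit edge at $x$ is the abelian Lie group $\pi_2(Y,x)$, with Lie algebra $\mathfrak p=\ker\partial_x$. The exponential map defines a simplicial map $K(\mathfrak p,2)\to Y$ from the Eilenberg--Mac Lane object, whose 1-jet is the inclusion $\mathfrak p[2]\to Z$. We claim that, for small $b\in\Omega^2(\Delta^2,\mathfrak p)$,
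\begin{equation}\label{eq:hol}
\on{hol}(x+b)=\exp\Big(c\int_{\Delta^2}b\Big),
\end{equation}
where $c\neq0$ is a constant depending only on conventions.

The controls of $x+b$ involve only the $\mathsf v_a$ of degree $-2$, whose lifts are unique by (D2). So we may compute the holonomy in $K(\mathfrak p,2)$, where everything is linear. Up to non-zero normalizing constants, $A_i$ is the primitive $\alpha_i$ of $b$ which vanishes on rays from the vertex $i$. The cocycle relation in $K(\mathfrak p,2)_3$ shows that the base component of $A_{\{0,1\}}$ is the primitive of $\alpha_0-\alpha_1$ which vanishes at the vertex $1$. Its value at the vertex $2$ is $\int_{12}(\alpha_0-\alpha_1)=\int_{\Delta^2}b$. This proves \eqref{eq:hol}.

Now let $w\in\mc N_x$. There is a field on $\Delta^3$ with one face equal to $x+\nu w$ and the others constant. Choose a linear triangulation of $\Delta^3$, with ordered vertices, so fine that $\on{hol}$ is defined on all its simplices and \eqref{eq:hol} applies on the boundary. We get a simplicial map from a triangulated ball to $Y$, which sends all boundary edges to units. By the homotopy addition theorem, the product of the oriented boundary triangles is trivial in $\pi_2(Y,x)$. By \eqref{eq:hol}, this says that $\exp(cw)=1$.

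The exponential map of $\mc G$, defined by a connection on its Lie algebroid, is injective on a neighbourhood of the zero section. On the isotropy Lie algebras it is the group exponential \cite{CF}. So $w$ is either zero or lies outside a fixed neighbourhood of the zero section. \qed

\begin{remark}
Only \S~\ref{sec:form} needs the symplectic form. Elsewhere, the $\mathsf v_a$ can be any generators of the vertical vector fields with bounded anchors. So every $NQ$-manifold of degree at most 2 is the 1-jet of a Lie 3-groupoid, and (b) is equivalent to (c) for all of them.
\end{remark}

\subsection{Examples}
\begin{example}[A non-integrable Courant algebroid]
This example is modelled on the familiar non-integrable Poisson structures on $S^2\times\R$. Let $\on{vol}$ be a volume form on $S^3$ of total volume 1, and let $f\in C^\infty(S^1)$. The exact Courant algebroids over $S^3$ with 3-forms $f(t)\on{vol}$ assemble into a Courant algebroid over $M=S^3\times S^1$. Explicitly, $Z=T^*[2](T[1]S^3\times S^1)$, and $Q$ has Hamiltonian $\xi^ap_a+f(t)\on{vol}$. Here $\ker\partial=\R\,dt$, and
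$$Qt=0,\qquad Qp_t=\pm f'(t)\on{vol}.$$
A field on $\Delta^3$ thus consists of a constant $t$, a field in the exact Courant algebroid over a map $y:\Delta^3\to S^3$, and a 2-form $b$ with $db=\pm f'(t)y^*\!\on{vol}$. The exact Courant algebroid is isomorphic to $T[1]T^*[1]S^3$ as an $NQ$-manifold \cite[\S4]{LBS}. So every $y$ which is constant near the boundary lifts to a field which is constant there. By Stokes' theorem and the relative Poincar\'e lemma,
$$\mc N_{(y,t)}=\mathbb Z\,f'(t)\,dt.$$
If $f$ is not constant, then $f'$ takes arbitrarily small non-zero values on the compact manifold $S^1$. In that case no Lie 2-groupoid integrates $Z$. So the number 3 in Theorem~\ref{thm:A} cannot be lowered.
\end{example}

The manifold $X_2'$ in Theorem~\ref{thm:B} may fail to be Hausdorff. In the exact case, a direct modification of the construction in \cite{LBS} avoids this.

\begin{proposition}
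Every exact Courant algebroid is integrated by a Hausdorff strictly-2-symplectic Lie 2-groupoid.
\end{proposition}
\begin{proof}
Let $\kappa$ be the background 3-form, and choose a Riemannian metric. On a neighbourhood $U_0$ of the diagonal, let $q_t(x,y)$ be the point at time $t$ on the short geodesic from $x$ to $y$. Let $\alpha_t$ be the pullback of the canonical symplectic form to $q_t^*T^*M$, and identify these bundles by parallel transport. The local integration in \cite{LBS} has this bundle as its space of edges, and its simplices are determined by their edges. Its form is $\delta(\alpha_{1/2}-\mu)$, where $\mu\in\Omega^2(U_0)$ is obtained by integrating $\kappa$ along geodesics, and $d\mu=d_1^*\kappa-d_0^*\kappa$.

Replacing $\alpha_{1/2}$ by $\alpha_{1/5}$ does not change the 1-jet. Indeed, on $E_1\R^{0|1}$ the covector is a multiple of $\theta_1-\theta_0$, while $q_t$ and the parallel transport are independent of $t$ modulo $\theta_1-\theta_0$. After shrinking $U_0$, the map $q=q_{1/5}$ is a submersion satisfying
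\begin{equation}\label{eq:cone}
\tfrac15|v_y|\leq|v_x|\leq\tfrac25|v_y|\qquad\text{for all }(v_x,v_y)\in\ker dq,
\end{equation}
since $|v_x|=\frac14|v_y|$ on the diagonal. Cover $M\times M$ by countably many small balls $U_i$, $i\geq1$. On each, choose a submersion $q:U_i\to\R^{\dim M}$ satisfying \eqref{eq:cone}, and a primitive $\mu$ of $d_1^*\kappa-d_0^*\kappa$.

Let $X_1$ be the disjoint union, over $i\geq0$, of the pullbacks by $q$ of the cotangent bundles, and let $\alpha$ be the pulled back symplectic form. Let $X_n$ consist of all families of edges $(g_{ij})_{0\leq i<j\leq n}$ with matching vertices. Since $X_1\to M\times M$ is a surjective submersion, $X$ is a Hausdorff Lie 2-groupoid. The form $\delta(\alpha-\mu)$ is closed and multiplicative, and its germ integrates the Courant algebroid.

Consider the map $(x_0,x_1,x_2)\mapsto(q(x_0,x_1),q(x_1,x_2),q(x_0,x_2))$ on the base of $X_2$. By \eqref{eq:cone}, a vector in the kernel of its derivative satisfies $\frac15|v_2|\leq|v_0|\leq\frac4{25}|v_2|$, so it is zero. The map is therefore a local diffeomorphism. Hence $\delta(\alpha-\mu)$ is locally the canonical form of a cotangent bundle plus a closed form from the base, and it is symplectic.
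\end{proof}

\end{document}
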